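\documentclass[12pt]{article}

\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newcommand{\dP}{\mathbb{P}}
\newcommand{\dQ}{\mathbb{Q}}
\newcommand{\dE}{\mathbb{E}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{question}[lemma]{Question}

\title{Ground states and ballisticity for random walks in random environment on non-amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study non-reversible random walks in a uniformly elliptic i.i.d., or finitely dependent, random environment on a Cayley graph. For a periodic environment, the long time behavior is read off from a Perron--Frobenius eigenvector. For a random one, the corresponding invariant density may not exist.

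We show that on \emph{every non-amenable group} it exists, at any strength of the disorder, and that the walk has a deterministic positive speed. On hyperbolic groups we also prove a quenched central limit theorem. Earlier results on the speed in this model were confined to trees.

Following Ab\'ert, Arras and Kim, we obtain the density as a global ground state on the foliated space of environments. In place of their perturbation argument, we show that the entropy of an approximate ground state is bounded by a multiple of its own logarithm.
\end{abstract}

\section{Introduction}

Let $\Gamma$ be a group with a finite symmetric generating set $S$, word length $|\cdot|$ and metric $d(x,y)=|x^{-1}y|$. Fix $0<\kappa\le 1/|S|$. An \emph{environment} is a family $\omega=(\omega_x)_{x\in\Gamma}$ of probability measures on $S$ with $\omega_x(s)\ge\kappa$ for all $x$ and $s$. It defines a Markov chain $(X_n)$ on $\Gamma$ with transition probabilities $p(x,xs)=\omega_x(s)$. The group acts on the space $\Omega$ of environments by $(T_x\omega)_y=\omega_{xy}$.

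We draw $\omega$ from a $T$-invariant law $\dP$ of \emph{finite range} $R\ge0$. This means that the restrictions of $\omega$ to two sets at distance greater than $R$ are independent. The case $R=0$ is the i.i.d.\ model. The \emph{environment seen from the walker}, $T_{X_n}\omega$, is a Markov chain on $\Omega$ with transition operator
\[
\Pi f(\omega)=\sum_{s\in S}\omega_e(s)f(T_s\omega).
\]

For periodic environments this chain is finite, and for random conductances it has an explicit reversible measure. Outside such cases, it is a basic problem of the subject to decide whether it has an invariant probability measure that is absolutely continuous with respect to $\dP$; see \cite{BS,Zeitouni}. The answer can be negative: on $\dZ$ there are i.i.d.\ environments in which the walk is transient with zero speed \cite{Solomon}. Our main result solves the problem for all non-amenable groups.

\begin{theorem}\label{thm:1}
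Let $\Gamma$ be non-amenable and let $\dP$ have finite range. Then there is a unique $\Pi$-invariant probability measure $\dQ\ll\dP$. It is equivalent to $\dP$, and its density $\varphi$ satisfies
\begin{equation}\label{eq:moments}
\dE\big[\varphi^{1+c}+\varphi^{-c}\big]\le C,
\end{equation}
where $c,C>0$ depend only on $\Gamma,S,\kappa$ and $R$.
\end{theorem}

The environment is not assumed to be weakly disordered, isotropic or drifted. In particular, it may contain arbitrarily large balls in which all local drifts point to the center. Our next result says that such traps never reduce the speed to zero.

\begin{theorem}\label{thm:2}
Under the assumptions of Theorem \ref{thm:1}, there are constants $v,h>0$ such that for $\dP$-a.e.\ $\omega$, the walk started at $e$ satisfies almost surely
\[
\frac{|X_n|}{n}\longrightarrow v,\qquad -\frac1n\log p^n(e,X_n)\longrightarrow h .
\]
Both constants have a positive lower bound depending only on $\Gamma,S,\kappa$ and $R$.
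\end{theorem}

On hyperbolic groups, for instance surface groups and cocompact lattices of $\mathbb H^d$, we also identify the fluctuations.

\begin{theorem}\label{thm:3}
Let $\Gamma$ be a non-elementary hyperbolic group and let $\dP$ have finite range. There is a constant $\sigma>0$ such that for $\dP$-a.e.\ $\omega$, the law of $(|X_n|-vn)/\sqrt n$ in the environment $\omega$ converges to $\mathcal N(0,\sigma^2)$.
\end{theorem}

The closest earlier results concern trees. Athreya, Bandyopadhyay and Dasgupta \cite{ABD} studied the i.i.d.\ model when the Cayley graph is a tree. They proved a positive lower speed for large enough $\kappa$, and conjectured a law of large numbers with positive speed for all $\kappa$. With Sahasrabudhe \cite{ABDS} they proved this, together with an annealed central limit theorem. Related models on trees are treated in \cite{LP,Aidekon,CTU}. On a tree every nearest-neighbor chain is reversible and every edge disconnects the graph, and both features are lost on a general group. As far as we know, the three theorems above were open even for surface groups.

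For reversible walks in a stationary environment, positive speed is a known consequence of non-amenability \cite{BLS}; there the invariant measure is given in advance. On $\dZ^d$, invariant densities have been constructed under additional hypotheses, such as ballisticity in dimension $d\ge4$ \cite{BCR} or a Dirichlet law \cite{Sabot}. The recent solution of the ballisticity conjecture \cite{OpenAI} derives positive speed on $\dZ^d$ from directional transience. We make no assumption on the behavior of the walk.

Our starting point is the work of Ab\'ert, Arras and Kim \cite{AAK} on Brownian motion in Poissonian potentials on $\mathbb H^d$. They look for a ground state on the foliated space of all configurations, where the spectral theory is governed by the regular representation, and then restrict it to the leaves. We do the same for the adjoint of $\Pi$. The restriction of $\varphi$ to a leaf is an infinite invariant measure for the walk in that environment.

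In \cite{AAK} the ground state comes from perturbation theory, which requires small disorder. We use the regular representation differently. It forces walks started at two random points to avoid each other, in any stationary environment. This is a quantitative form of the principle that the Liouville property implies amenability \cite{Kaimanovich,BK}. With finite range, it yields a doubly exponential concentration bound, Theorem \ref{thm:4}. That bound is strong enough to be used under a measure of which we know only the relative entropy $H$. For the approximate ground states it leads to
\[
H\le C\log(H+2),
\]
and so their entropy stays bounded.

Our bound on the upper tail of $\varphi$ is only polynomial, and we cannot answer the following.

\begin{question}
Does $\varphi$ have finite moments of all orders?
\end{question}

\section{Preliminaries}

\paragraph{Notation.}
From now on $\Gamma$ is non-amenable and $\dP$ has range $R$. Positive constants $c,C$ depend only on $\Gamma,S,\kappa,R$ unless stated otherwise, and may change from line to line. We write $P^\omega_x,E^\omega_x$ for the quenched law and expectation of the walk started at $x$, and $\bP_x,\bE_x$ for the annealed ones, in which $\omega$ has law $\dP$. The subscript is omitted when $x=e$, and it may also be an initial distribution. We often identify a path with its set of vertices.

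\paragraph{The foliated space.}
The leaves of $\Omega$ are the orbits of $T$. A function $f$ on $\Omega$ restricts to the leaf through $\omega$ as $f_\omega(x)=f(T_x\omega)$. By the invariance of $\dP$, the adjoint of $\Pi$ in $L^2(\dP)$ is
\[
\Pi^*f(\omega)=\sum_x f_\omega(x)\,p(x,e).
\]
A \emph{ground state} is a probability density $\varphi$ with $\Pi^*\varphi=\varphi$. Equivalently, $\varphi\,\dP$ is $\Pi$-invariant. On the leaves, the equation reads $\sum_x\varphi_\omega(x)p(x,y)=\varphi_\omega(y)$.

\paragraph{Killed walks.}
Let $\theta\in[\frac12,1)$ and let $\tau$ be an independent lifetime, with $\bP(\tau\ge n)=\theta^n$. Put
\[
G(x,y)=\sum_{n\ge0}\theta^np^n(x,y),\qquad \pi_x(y)=(1-\theta)G(x,y),
\]
so that $\pi_x$ is the law of $X_\tau$ under $P_x^\omega$. Let $F(x,y)$ be the quenched probability that the walk from $x$ visits $y$ by time $\tau$. With $b=\kappa/2$, the Markov property gives
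\begin{equation}\label{eq:green}
G(x,y)=F(x,y)G(y,y),\quad G(x,z)\ge F(x,y)G(y,z),\quad F(x,y)\ge b^{d(x,y)} .
\end{equation}
All our estimates will be uniform in $\theta$.

\paragraph{The regular representation.}
Let $\rho$ be the norm on $\ell^2(\Gamma)$ of the transition operator of simple random walk. Kesten's theorem \cite{Kesten} states that $\rho<1$ for non-amenable $\Gamma$. Let $\mu_r$ be the law of simple random walk after $r\ge1$ steps. Its support is $S^r$, and $\mu_r(y)\le\rho^r$ for all $y$.

A family $(q_y^\omega)_{y\in\Gamma}$ of probability measures on $\Gamma$ is \emph{equivariant} if $q_y^{T_g\omega}(z)=q^\omega_{gy}(gz)$. Examples are $\pi_y$, $\dE\pi_y$ and $p^n(y,\cdot)$. Part (a) below is the Ramanujan property of \cite{AAK}, which for Bernoulli shifts is in \cite{LN}.

\begin{lemma}\label{lem:reg}
\begin{enumerate}
\item[(a)] If $f\in L^2(\dP)$ has mean zero, then $\|\sum_y\mu_r(y)f\circ T_y\|_2\le\rho^r\|f\|_2$.
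\item[(b)] For every equivariant family, $\dE\sum_z\big(\sum_y\mu_r(y)\sqrt{q_y(z)}\big)^2\le\rho^{2r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator in (a) is $A^r$, where $Af=|S|^{-1}\sum_sf\circ T_s$ is self-adjoint. Let $f$ have mean zero and depend on finitely many sites. Then $\langle f\circ T_y,f\rangle=0$ for all but finitely many $y$, so $\|A^nf\|_2^2=O(\rho^{2n})$. Hence the spectral measure of $f$ is supported in $[-\rho,\rho]$. Such functions are dense among those of mean zero.

For (b), put $\Psi(\omega,y)=\sqrt{q_y^\omega(e)}$, so that $\sqrt{q^\omega_y(z)}=\Psi(T_z\omega,z^{-1}y)$. By invariance, the left side equals
\[
\dE\sum_z\Big(\sum_y\mu_r(y)\Psi(\omega,z^{-1}y)\Big)^2\le\rho^{2r}\,\dE\sum_yq_y(e)=\rho^{2r}\,\dE\sum_yq_e(y^{-1})=\rho^{2r}.\qedhere
\]
\end{proof}

\section{The foliated random walk}

In this section we fix $r\ge1$ and write $\mu=\mu_r$ and $\delta=\rho^r$. We show that if the walk starts from $\mu$, then quenched averages are close to annealed ones outside a very small set of environments. Comparing two walks in one environment with two independent walks is a standard device, see \cite{BS}.

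\begin{lemma}\label{lem:avoid}
Two independent paths with law $\bP_\mu$ come within distance $2R$ of each other with probability at most $C\delta^2$.
\end{lemma}

\begin{proof}
It suffices to prove this for killed paths, uniformly in $\theta$, and let $\theta\to1$. If two finite paths are at distance greater than $R$, then their quenched probabilities are independent random variables. So the probability that the two paths stay at distance greater than $2R$ does not change if we run them in one common environment.

Fix this environment and the starting points $y,y'$. Let $U=\{z:\pi_y(z)>\pi_{y'}(z)\}$. Suppose that the first path visits $x$, the second visits $x'$, and $d(x,x')\le2R$. By \eqref{eq:green} we have $\pi_{x'}\ge b^{2R}\pi_x$. Therefore
\[
\pi_x(U^c)\ge\tfrac12\qquad\text{or}\qquad\pi_{x'}(U)\ge\tfrac12b^{2R}.
\]
By the strong Markov property, the first path visits a point of the first kind with probability at most $2\pi_y(U^c)$. The second path visits a point of the second kind with probability at most $2b^{-2R}\pi_{y'}(U)$. Finally,
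\[
\pi_y(U^c)+\pi_{y'}(U)=\sum_z\min\{\pi_y(z),\pi_{y'}(z)\}\le\sum_z\sqrt{\pi_y(z)\pi_{y'}(z)} .
\]
Average over $y,y',\omega$ and apply Lemma \ref{lem:reg}(b).
\end{proof}

\begin{theorem}[Self-averaging]\label{thm:4}
Let $\Phi$ be a function of finitely many steps of the path, or a uniform limit of such functions, with $|\Phi|\le1$. Then
\[
\dP\big(|E_\mu^\omega\Phi-\bE_\mu\Phi|>C\delta^{1/4}\big)\le8\exp\big(-\delta^{-1/6}/8\big).
\]
\end{theorem}

\begin{proof}
We may assume that $\Phi$ depends on $\gamma=(X_0,\dots,X_N)$, and we consider only paths of this length. For $K\subset\Gamma$ put
\[
a(K)=\bP_\mu\big(d(\gamma,K)\le R\big).
\]
This set function is increasing and subadditive. Lemma \ref{lem:avoid} gives $a(\{z\})^2\le C\delta^2$ for every $z$, and also $\bE_\mu\,a(\gamma)\le C\delta^2$. Call $\gamma$ \emph{heavy} if $a(\gamma)>\delta$. Then $\bP_\mu(\text{heavy})\le C\delta$. Let $\Phi'$ equal $\Phi$ on paths that are not heavy, and $0$ on the others.

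Sample $\omega$, and then $k$ independent paths $\gamma_1,\dots,\gamma_k$ from $P^\omega_\mu$. Let $\hat\gamma_i$ be $\gamma_i$ stopped at the first time $n$ with $a(\{X_0,\dots,X_n\})>\delta$, or at time $N$ if there is none. Then $a(\hat\gamma_i)\le C\delta$, and $\Phi'(\gamma_i)$ is a function of $\hat\gamma_i$.

Condition on the values of $\hat\gamma_1,\dots,\hat\gamma_{i-1}$, and let $K$ be their union. The quenched probability of these values depends only on $\omega|_K$. Hence for each path $\gamma$ with $d(\gamma,K)>R$, the conditional probability that $\gamma_i=\gamma$ is exactly $\bP_\mu(\gamma)$. The conditional law of $\gamma_i$ is thus within total variation distance $a(K)\le Ck\delta$ of $\bP_\mu$.

By Azuma's inequality, the average of $\Phi'(\gamma_1),\dots,\Phi'(\gamma_k)$ is within $Ck\delta+s$ of $\bE_\mu\Phi'$, except with probability $2e^{-ks^2/8}$. By Hoeffding's inequality conditionally on $\omega$, the same average is within $s$ of $E^\omega_\mu\Phi'$, except with probability $2e^{-ks^2/2}$. Take $k=\lceil\delta^{-2/3}\rceil$ and $s=\delta^{1/4}$. We get
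\[
\dP\big(|E_\mu^\omega\Phi'-\bE_\mu\Phi'|>C\delta^{1/4}\big)\le4\exp\big(-\delta^{-1/6}/8\big).
\]
Applied to the constant function $1$, this gives $P_\mu^\omega(\text{heavy})\le C\delta^{1/4}$ outside an event of the same small probability. The two bounds together prove the theorem.
\end{proof}

We apply this to the mass shared by the measures $\pi_y$ near the identity,
\[
u_r(\omega)=\sum_z\min_{y\in S^r}\pi_y(z)\in[0,1].
\]

\begin{lemma}\label{lem:u}
If $f$ is a probability density on $\Omega$ and $H=\dE[f\log f]$, then
\[
\dE[fu_r]\le C(H+1)\rho^{r/6}.
\]
\end{lemma}

\begin{proof}
Put $\bar\pi_y=\dE\pi_y$ and $\bar\pi=\sum_y\mu(y)\bar\pi_y$, which is positive everywhere. Call a pair $(y,z)$ \emph{ambiguous} if $\bar\pi_y(z)<2\bar\pi(z)$. Let $\varepsilon(\omega)$ be the $P^\omega_\mu$-probability that $(X_0,X_\tau)$ is ambiguous.

For each $z$, Markov's inequality shows that the points $y$ with $(y,z)$ ambiguous have $\mu$-measure at least $\frac12$. So $u_r\le2\varepsilon$. On the other hand, Cauchy--Schwarz and Lemma \ref{lem:reg}(b) give
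\[
\dE\varepsilon\le\sum_z\sum_y\mu(y)\sqrt{2\bar\pi_y(z)\bar\pi(z)}\le\sqrt2\,\delta .
\]
After averaging over $\tau$, Theorem \ref{thm:4} applies to $\varepsilon$. Thus $u_r\le C\delta^{1/4}$ outside an event $B$ with $\dP(B)\le8e^{-\lambda}$, where $\lambda=\delta^{-1/6}/8$. The entropy inequality $\dE[fg]\le H+\log\dE e^g$, with $g=\lambda\one_B$, gives $\dE[f\one_B]\le(H+\log9)/\lambda$.
\end{proof}

\section{Proof of Theorem \ref{thm:1}}

Our approximate ground states are the probability densities
\[
\varphi_\theta=(1-\theta)\sum_{n\ge0}\theta^n(\Pi^*)^n\one,\qquad\text{that is,}\qquad\varphi_\theta(T_y\omega)=\sum_x\pi_x(y).
\]
Fix $\theta$ and put $H=\dE[\varphi_\theta\log\varphi_\theta]\ge0$. Since $(\Pi^*)^n\one\le|S|^n$ and $s\log s$ is convex, $H$ is finite. By Lemma \ref{lem:u},
\begin{equation}\label{eq:eta}
\eta_r:=\dE[\varphi_\theta u_r]\le C(H+1)\rho^{r/6}.
\end{equation}

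Run the walk from $e$ under $\bP$. Let $t,t'$ be independent copies of $\tau$, and put $\xi=X_{t+t'}$. The environment $T_{X_t}\omega$ has density $\varphi_\theta$, so
\begin{equation}\label{eq:H}
H=\bE\big[\log\varphi_\theta(T_{X_t}\omega)\big].
\end{equation}
We first show that $X_t$ is hard to reach from the earlier points of the path. We then bound $\varphi_\theta(T_{X_t}\omega)$ by decomposing it along the path, in the manner of the spine method for branching processes \cite{LPP}.

\begin{lemma}\label{lem:decay}
For all integers $r,L\ge1$ there is an event $B$ with $\bP(B)\le8\eta_r$ such that for every $j\ge rL$,
\[
\bE\Big[\sqrt{F(X_{t-j},X_t)}\;;\;\{t\ge j\}\setminus B\Big]\le\exp(-b^rL/16).
\]
\end{lemma}

\begin{proof}
Say that $x$ is \emph{flat for $z$} if $G(xy,z)>G(x,z)/4$ for all $y\in S^r$. The set of $z$ for which $x$ is flat has $\pi_x$-measure at most $4u_r(T_x\omega)$. For every $i\ge0$,
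\[
P^\omega(t\ge i,\ X_{t-i}=x,\ \xi=z)=\pi_e(x)\,\theta^i\sum_yp^i(x,y)\pi_y(z)\le\pi_e(x)\pi_x(z).
\]
So the probability that $t\ge i$ and $X_{t-i}$ is flat for $\xi$ is at most $4\eta_r$. Let $B$ be the event that $t\ge rL$ and more than half of $X_{t-r},X_{t-2r},\dots,X_{t-Lr}$ are flat for $\xi$. By Markov's inequality, $\bP(B)\le8\eta_r$.

Now fix $\omega$ and $z$, and write $\psi=G(\cdot,z)$. We have $\theta^k\sum_yp^k(x,y)\psi(y)\le\psi(x)$. The identity $2\sqrt q=1+q-(1-\sqrt q)^2$ therefore gives
\[
\theta^k\sum_yp^k(x,y)\sqrt{\frac{\psi(y)}{\psi(x)}}\le1-\frac{\theta^k}2\sum_yp^k(x,y)\bigg(1-\sqrt{\frac{\psi(y)}{\psi(x)}}\bigg)^2 .
\]
If $k=r$ and $x$ is not flat for $z$, then the right side is at most $1-b^r/8$. Put $w(x)=(1-b^r/8)^{-1}$ in that case, and $w(x)=1$ if $x$ is flat for $z$. We have shown
\begin{equation}\label{eq:super}
w\cdot\theta^rp^r\sqrt\psi\le\sqrt\psi,\qquad\theta p\sqrt\psi\le\sqrt\psi .
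\end{equation}

The quenched probability that $t\ge j$, $(X_{t-j},\dots,X_t)=(x_0,\dots,x_j)$ and $\xi=z$ equals
\[
\pi_e(x_0)\,\theta^j\prod_{i=1}^jp(x_{i-1},x_i)\;(1-\theta)\psi(x_j).
\]
Multiply this by $\sqrt{\psi(x_0)/\psi(x_j)}\prod_{i=1}^Lw(x_{j-ir})$ and sum over $x_j,\dots,x_1$, in this order. Using the first inequality in \eqref{eq:super} $L$ times and then the second $j-rL$ times, we obtain at most $\pi_e(x_0)\pi_{x_0}(z)$. This sums to $1$ over $x_0$ and $z$.

To conclude, note that $F(x_0,x_j)\le\psi(x_0)/\psi(x_j)$ by \eqref{eq:green}, and that outside $B$ the product of the weights $w$ is at least $\exp(b^rL/16)$.
\end{proof}

Define two random variables, both at least $1$, by
\[
Z_1=G(X_t,X_t),\qquad Z_2=\max_{0\le j\le t}\,(j+1)^2F(X_{t-j},X_t).
\]

\begin{lemma}\label{lem:tails}
For $i=1,2$ and $s\ge1$, we have $\bP(Z_i>s)\le C(H+1)s^{-c}$.
\end{lemma}

\begin{proof}
Suppose that $u_r(\omega)<\frac12$. Then some $y\in S^r$ has $F(y,e)<\frac12$, since otherwise \eqref{eq:green} would give $\pi_y\ge\pi_e/2$ for all $y\in S^r$. With probability at least $b^r/2$, the killed walk from $e$ follows a geodesic to $y$ and never returns to $e$. So $G(e,e)\le2b^{-r}$. It follows that $\bP(Z_1>2b^{-r})\le2\eta_r$, and \eqref{eq:eta} gives the claim for $Z_1$.

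Let $J\ge C$ be a power of $2$. Let $r$ be the largest integer with $b^r\ge J^{-1/2}$, and let $L=\lfloor J/r\rfloor$. Then $b^rL\ge c\sqrt J/\log J$ and $\rho^{r/6}\le CJ^{-c}$. Let $D_J$ be the event that $F(X_{t-j},X_t)>(2J)^{-2}$ for some $j\le t$ with $J\le j<2J$. By Lemma \ref{lem:decay}, Markov's inequality and \eqref{eq:eta},
\[
\bP(D_J)\le8\eta_r+2J^2\exp\big(-c\sqrt J/\log J\big)\le C(H+1)J^{-c}.
\]
If none of $D_J,D_{2J},D_{4J},\dots$ occurs, then $Z_2\le J^2$. Summing the probabilities proves the claim for $Z_2$.
\end{proof}

\begin{lemma}\label{lem:spine}
There is a random variable $Y\ge0$ with $\bE Y\le C$ and $\varphi_\theta(T_{X_t}\omega)\le YZ_1Z_2$.
\end{lemma}

\begin{proof}
Let $K$ be the set of points within distance $R$ of $\{X_0,\dots,X_t\}$. For $z\in K$, let $W(z)$ be $1-\theta$ times the sum, over all $x\in\Gamma$, of the quenched probability that a new killed walk from $x$ visits $K$ and does so first at $z$. Since $X_t\in K$, the strong Markov property gives
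\[
\varphi_\theta(T_{X_t}\omega)=\sum_x\pi_x(X_t)=\sum_{z\in K}W(z)\,G(z,X_t).
\]
Condition on $t$ and on $X_0,\dots,X_t$. The quenched probability of this path depends only on the environment at its vertices. So the environment outside $K$ keeps its original law. For fixed $K$, the variable $W(z)$ depends only on the environment outside $K$, and $W(z)\le\varphi_\theta(T_z\omega)$. Hence its conditional mean is at most $1$.

If $d(z,X_{t-j})\le R$, then \eqref{eq:green} gives
\[
G(z,X_t)\le b^{-R}G(X_{t-j},X_t)=b^{-R}F(X_{t-j},X_t)Z_1\le b^{-R}(j+1)^{-2}Z_1Z_2 .
\]
We may thus take $Y=b^{-R}\sum_{j=0}^t(j+1)^{-2}\sum_{z:\,d(z,X_{t-j})\le R}W(z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
By Lemma \ref{lem:tails},
\[
\bE\log Z_i\le\int_0^\infty\min\{1,C(H+1)e^{-cs}\}\,ds\le C\log(H+2).
\]
Together with \eqref{eq:H} and Lemma \ref{lem:spine}, this gives $H\le C\log(H+2)$. Since $H$ is finite, we conclude that $H\le C$, uniformly in $\theta$.

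Inserting this bound in Lemmas \ref{lem:tails} and \ref{lem:spine}, we get $\bP(\varphi_\theta(T_{X_t}\omega)>s)\le Cs^{-c}$. After decreasing $c$, it follows that
\[
\dE\varphi_\theta^{1+c}=\bE\big[\varphi_\theta(T_{X_t}\omega)^c\big]\le C .
\]
Let $\varphi$ be a weak limit point of $\varphi_\theta$ in $L^{1+c}(\dP)$ as $\theta\to1$. It is a probability density with the same moment bound. The operator $\Pi^*$ is bounded on $L^{1+c}$, and $\varphi_\theta-\theta\Pi^*\varphi_\theta=1-\theta$. So $\varphi$ is a ground state.

For the lower tail, let $U=\{\varphi\ge\frac12\}$. H\"older's inequality gives $\dP(U)\ge c$. The ground state equation gives $\varphi(\omega)\ge\kappa^r\varphi(T_y\omega)$ for $y\in S^r$. So $\sum_y\mu_r(y)\one_U\circ T_y$ vanishes on $\{\varphi<\kappa^r/2\}$. Lemma \ref{lem:reg}(a), applied to $\one_U-\dP(U)$, shows that
\[
\dP(\varphi<\kappa^r/2)\le\rho^{2r}/\dP(U)^2\le C\rho^{2r}.
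\]
This proves \eqref{eq:moments}, and $\dQ=\varphi\,\dP$ is equivalent to $\dP$.

Uniqueness follows by Kozlov's argument \cite{Kozlov}. If $f$ is bounded and $\Pi f=f$, then stationarity gives $\int\sum_s\omega_e(s)(f\circ T_s-f)^2\,d\dQ=0$. Thus $f$ is $T$-invariant, and so it is constant by Lemma \ref{lem:reg}(a). Hence, when $\omega$ has law $\dQ$, the stationary sequence $(T_{X_n}\omega,X_n^{-1}X_{n+1})$ is ergodic. By the ergodic theorem, any invariant probability measure absolutely continuous with respect to $\dQ$ equals $\dQ$.
\end{proof}

\section{Speed and fluctuations}

We write $\bP_\dQ,\bE_\dQ$ for the annealed law and expectation when $\omega$ has law $\dQ$. By \eqref{eq:moments} and H\"older's inequality, every event $B$ satisfies
\begin{equation}\label{eq:compare}
\bP_\dQ(B)\le C\,\bP(B)^c,\qquad\bP(B)\le C\,\bP_\dQ(B)^c .
\end{equation}
Once $\dQ$ is available, the speed is obtained by the usual entropy method \cite{KV,BC}.

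\begin{proof}[Proof of Theorem \ref{thm:2}]
Under $\bP_\dQ$, both $|X_n|$ and $-\log p^n(e,X_n)$ are integrable subadditive cocycles over an ergodic system. Kingman's theorem gives deterministic limits $v$ and $h$, and these limits also hold $\bP$-a.s. Moreover $h=\lim\mathsf H_n/n$, where $\mathsf H_n$ is the $\dQ$-mean of the Shannon entropy of $p^n(e,\cdot)$. A ball of radius $k$ has at most $(|S|+1)^k$ points, so $h\le v\log(|S|+1)$. It remains to bound $h$ from below.

By stationarity, $\mathsf H_{n+r}-\mathsf H_n$ is the $\dQ$-mean of
\[
I=\sum_yp^r(e,y)\,\mathrm{KL}\big(p^n(y,\cdot)\,\big\|\,p^{n+r}(e,\cdot)\big).
\]
The relative entropy satisfies $\mathrm{KL}(q\|q')\ge2(1-\sum_z\sqrt{q(z)q'(z)})\ge0$, and $p^r(e,y)\ge\kappa^r\mu_r(y)$. By Cauchy--Schwarz,
\[
I\ge2\kappa^r(1-\Theta),\qquad\Theta=\Big\|\sum_y\mu_r(y)\sqrt{p^n(y,\cdot)}\Big\|_{\ell^2}\le1 .
\]
Lemma \ref{lem:reg}(b) gives $\dE\Theta^2\le\rho^{2r}$. By \eqref{eq:compare}, there is an $r\le C$ for which the $\dQ$-mean of $\Theta$ is at most $\frac12$ for all $n$. Then $\mathsf H_{n+r}-\mathsf H_n\ge\kappa^r$ for all $n$, and $h\ge\kappa^r/r$.
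\end{proof}

We turn to Theorem \ref{thm:3}. As in the work of Mathieu and Sisto \cite{MS} on walks with independent increments, we treat the distance as an almost additive quantity. Theorem \ref{thm:4} will stand in for independence. From here on, constants may also depend on the auxiliary exponents.

\paragraph{Overwhelming probability.}
A sequence of events holds with \emph{overwhelming probability} if the complements have probability $O(n^{-D})$ for every $D$. By \eqref{eq:compare}, it does not matter whether we use $\bP$ or $\bP_\dQ$. We write $\Xi_n\prec n^\alpha$, or $\Xi_n=O_\prec(n^\alpha)$, if for every $\epsilon>0$ we have $|\Xi_n|\le n^{\alpha+\epsilon}$ with overwhelming probability. We use two simple facts.
\begin{itemize}
\item By the stationarity of $\bP_\dQ$, an event of overwhelming probability holds, with overwhelming probability, simultaneously for all time shifts up to $n$.
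\item Suppose that $|\Xi_n|$ is bounded by a fixed power of $n$ and that $\Xi_n\prec n^\alpha$, with $\alpha\ge0$. Then $E^\omega|\Xi_n|\prec n^\alpha$ by Markov's inequality, and every $L^q$ norm of $\Xi_n$, $q<\infty$, is $O(n^{\alpha+\epsilon})$.
\end{itemize}

\paragraph{Free steps.}
We build the walk with independent coins, as in \cite{CZ}. With probability $\kappa|S|$ a step is \emph{free}, that is, uniform on $S$. Otherwise it is drawn with weights proportional to $\omega_x(s)-\kappa$. Given $\epsilon\in(0,\frac14]$ and a large $n$, let $r$ be the largest integer with $\kappa^r\ge n^{-\epsilon}$. Then $r\le C\log n$ and $\rho^r\le Cn^{-c\epsilon}$, so the estimate of Theorem \ref{thm:4} holds with overwhelming probability.

Let $\zeta$ be the first multiple of $r$ that is followed by $r$ free steps. It is independent of $\omega$, its mean is at most $rn^\epsilon$, and $\zeta\prec n^\epsilon$. Given $\omega$, $\zeta$ and $X_0,\dots,X_\zeta$,
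\begin{equation}\label{eq:restart}
\text{the path }(X_\zeta^{-1}X_{\zeta+r+k})_{k\ge0}\text{ has law }P_{\mu_r}^{T_{X_\zeta}\omega}.
\end{equation}

Put $\ell(j,k)=d(X_j,X_k)-v(k-j)$ and $\ell_n=\ell(0,n)$, so that $|\ell_n|\le n$.

\begin{lemma}\label{lem:mean}
There is $\beta\in(0,\frac14]$ with the following property. If $\alpha\in[\frac12,1]$ and $\ell_n\prec n^\alpha$, then
\[
E^\omega\ell_n^q-\bE_\dQ\ell_n^q\prec n^{q\alpha-\beta}\qquad(q=1,2).
\]
\end{lemma}

\begin{proof}
Define $r$ and $\zeta$ with $\epsilon=\frac14$, and let $\ell'=\ell(\zeta+r,\zeta+r+n)$. Then $|\ell'-\ell_n|\le2(\zeta+r)\prec n^{1/4}$. Since $\alpha\ge\frac12$, this gives $(\ell')^q-\ell_n^q\prec n^{q\alpha-1/4}$. By \eqref{eq:restart},
\[
E^\omega\ell_n^q=E^\omega\big[g(T_{X_\zeta}\omega)\big]+O_\prec(n^{q\alpha-1/4}),\qquad g(\omega)=E^\omega_{\mu_r}\ell_n^q .
\]
The law of $\ell_n$ is the same under $\bP_{\mu_r}$ as under $\bP$. So for any $\epsilon'>0$, truncating $\ell_n$ at $\pm n^{\alpha+\epsilon'}$ changes $g$ and $\dE g$ by $O_\prec(1)$. Theorem \ref{thm:4}, applied to the normalized truncated function, gives $g-\dE g\prec n^{q\alpha-\beta}$. Here $\beta\le\frac14$ is chosen so that $\rho^{r/4}\le Cn^{-\beta}$.

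The same bound holds at $T_{X_\zeta}\omega$, because $\zeta\le n$ with overwhelming probability. Therefore $E^\omega\ell_n^q-\dE g\prec n^{q\alpha-\beta}$. Averaging over $\dQ$ lets us replace $\dE g$ by $\bE_\dQ\ell_n^q$.
\end{proof}

\paragraph{Hyperbolicity.}
Assume now that $\Gamma$ is hyperbolic, and let $(x|y)=\frac12(|x|+|y|-d(x,y))$. There is a constant $\Delta$ such that geodesics from $e$ to $x$ and to $y$ stay within distance $\Delta$ up to time $(x|y)$. We also use the Morse lemma \cite[III.H.1.7]{BH}: in a hyperbolic geodesic space, a quasi-geodesic stays within bounded distance of any geodesic with the same endpoints. The bound depends only on the hyperbolicity and quasi-geodesic constants.

\begin{lemma}\label{lem:defect}
We have $\displaystyle\max_{0\le i\le j\le k\le n}|\ell(i,k)-\ell(i,j)-\ell(j,k)|\prec1$.
\end{lemma}

\begin{proof}
Fix $\epsilon\in(0,\frac14]$, define $r$ and $\zeta$ as above, and let $J=\lceil n^{2\epsilon}\rceil$. For $|w|=r+1$, let the \emph{shadow} of $w$ be the set of $z$ such that some geodesic from $e$ to $z$ is within $\Delta$ of $w$ at time $r+1$. There are at most $|S|^{r+1}\le n^C$ shadows. For any $w\in\Gamma$, the set $\{z:(w|z)\ge r+1\}$ lies in one of them.

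Fix a shadow, with center $w$, a point $x$, and a geodesic $(x_i)$ from $e$ to $x$. Suppose that $|y|\le r$ and that $yx$ lies in the shadow. In the triangle with vertices $e,y,yx$, the point at distance $r+1$ from $e$ on the side $[e,yx]$ is within $\Delta$ of the side $[y,yx]$. So $d(yx_i,w)\le2\Delta$ for some $i\le2r+1+\Delta$. This leaves at most $Cr$ possible values of $y$, of total $\mu_r$-measure at most $Cr\rho^r$.

Under $\bP_{\mu_r}$, the variables $X_0$ and $X_0^{-1}X_J$ are independent. Hence $X_J$ falls in any given shadow with probability at most $Cr\rho^r=o(1)$. By Theorem \ref{thm:2}, we also have $\bE_{\mu_r}d(X_0,X_J)=(v+o(1))J$. Theorem \ref{thm:4} and a union bound over the shadows show that, with overwhelming probability, both estimates hold for $P^\omega_{\mu_r}$ up to further $o(1)$ terms. Since $d(w,z)-|w|=|z|-2(w|z)$, for these $\omega$ we get
\[
E^\omega_{\mu_r}\big[d(w,X_J)-|w|\big]\ge(v-o(1))J\qquad\text{for all }w\in\Gamma .
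\]
With overwhelming probability, $T_{X_\zeta}\omega$ is also such an environment. We now use \eqref{eq:restart} and the fact that $\zeta+r$ has mean $o(J)$. It follows that, with overwhelming probability, $\omega$ satisfies
\begin{equation}\label{eq:progress}
E^\omega\big[d(w,X_J)-|w|\big]\ge vJ/2\qquad\text{for all }w\in\Gamma ,
\end{equation}
and so does $T_{X_k}\omega$ for every $k\le n$.

For fixed $i$, the sequence $m\mapsto d(X_i,X_{i+mJ})$ has increments bounded by $J$. Their conditional means are at least $vJ/2$ as long as \eqref{eq:progress} holds at the current position. Azuma's inequality shows that, with overwhelming probability, $d(X_i,X_{i+mJ})\ge vmJ/4$ whenever $m\ge J$ and $i+mJ\le n$. On this event,
\[
v(k-i)/4-J^2\le d(X_i,X_k)\le k-i\qquad(0\le i\le k\le n).
\]
After dividing both time and distance by $J^2$, the path is a quasi-geodesic with constants independent of $n$. By the Morse lemma, $X_j$ is within $CJ^2$ of a geodesic from $X_i$ to $X_k$. The maximum in the lemma is thus at most $CJ^2\le Cn^{4\epsilon}$, and $\epsilon$ was arbitrary.
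\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Let $e_n=\bE_\dQ\ell_n$. Then $e_n/n\to0$, and Lemma \ref{lem:defect} gives $|e_{2n}-2e_n|\le Cn^\epsilon$ for every $\epsilon\in(0,1)$. Summing over dyadic scales, we get $|e_n|\le Cn^\epsilon$.

Let $\alpha\in[\frac12,1]$ be the least exponent in this interval with $\ell_n\prec n^\alpha$. It exists by the definition of $\prec$. By Lemma \ref{lem:mean}, the quenched mean $m_n(\omega)=E^\omega\ell_n$ satisfies $m_n\prec n^{\alpha-\beta}$. Put $k=\lfloor n^{\beta/2}\rfloor$ and $L=\lfloor n/k\rfloor$, and define
\[
M_i=\ell(iL,(i+1)L)-m_L(T_{X_{iL}}\omega),\qquad0\le i<k .
\]
These are martingale differences under $P^\omega$. The subtracted means add up to $O_\prec(kL^{\alpha-\beta})$. The errors in Lemma \ref{lem:defect} and the last $n-kL$ steps contribute $O_\prec(k)$. Hence
\begin{equation}\label{eq:mart}
\ell_n=\sum_{i<k}M_i+O_\prec(n^{\alpha-\beta/2}).
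\end{equation}
Since $M_i\prec L^\alpha$, Burkholder's inequality in every $L^q(\bP_\dQ)$ gives
\[
\sum_{i<k}M_i\prec\sqrt k\,L^\alpha\le Cn^{\alpha-(\alpha-1/2)\beta/2}.
\]
If $\alpha>\frac12$, this and \eqref{eq:mart} contradict the minimality of $\alpha$. So $\alpha=\frac12$.

Next let $V_n=\bE_\dQ\ell_n^2$. By the Markov property, $\bE_\dQ[\ell_n\,\ell(n,n+j)]=\bE_\dQ[\ell_n\,m_j(T_{X_n}\omega)]$. Cauchy--Schwarz and Lemma \ref{lem:defect} then give
\[
|V_{n+j}-V_n-V_j|\le C(n+j)^{1-\beta/2}\qquad(n,j\ge1).
\]
The de Bruijn--Erd\H os lemma \cite{dBE} states that $a_n/n$ converges in $[-\infty,\infty)$ if $a_{n+j}\le a_n+a_j+f(n+j)$ with $f$ increasing and $\sum f(n)/n^2<\infty$. Thus $V_n/n$ tends to some $\sigma^2\in[0,\infty)$.

By Lemma \ref{lem:mean} with $q=2$, the quenched conditional variances of the $M_i$ add up to $kV_L+O_\prec(nL^{-\beta})$. Also $n^{-2}\sum_iE^\omega M_i^4\prec1/k$. By the Borel--Cantelli lemma, for $\dP$-a.e.\ $\omega$ the following three statements hold:
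\begin{itemize}
\item the sum of the conditional variances, divided by $n$, tends to $\sigma^2$ almost surely;
\item the Lyapunov ratio $n^{-2}\sum_iE^\omega M_i^4$ tends to $0$;
\item the error in \eqref{eq:mart} is $o(\sqrt n)$ almost surely.
\end{itemize}
The martingale central limit theorem \cite[Corollary 3.1]{HH} now shows that under $P^\omega$ the law of $\ell_n/\sqrt n$ tends to $\mathcal N(0,\sigma^2)$.

It remains to show that $\sigma>0$. Since $p^2(x,x)\ge\kappa^2$, we can write $p^2=\kappa^2\,\mathrm{Id}+(1-\kappa^2)\tilde p$ with $\tilde p$ a Markov kernel. So $X_{2n}$ is distributed as the $\tilde p$-chain at an independent time with law $\mathrm{Bin}(n,1-\kappa^2)$. By the de Moivre--Laplace theorem, the total variation distance between the binomial laws with $n$ and $n+\lfloor\sqrt n\rfloor$ trials stays bounded away from $1$ as $n\to\infty$. The same is then true for the quenched laws of $X_{2n}$ and $X_{2n+2\lfloor\sqrt n\rfloor}$. If $\sigma$ were $0$, the word lengths of these two points would be $2vn+o(\sqrt n)$ and $2vn+2v\sqrt n+o(\sqrt n)$ in probability. As $v>0$, their laws would be asymptotically singular, a contradiction.
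\end{proof}

\end{document}
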